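# Polynomial-Size Circuits Resilient to Short-Circuit Errors

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that every Boolean circuit has an equivalent circuit of *polynomial size* that stays correct when an adversary short-circuits a constant fraction of the gates on every root-to-leaf path. From a circuit of size $s$ and depth $d$ we obtain one of size $s\cdot d^{O(1)}$, depth $O(d)$ and resilience $1/40$. The best previous construction [Efremenko et al.; STOC'22] has size $s^{O(\log s)}$ and resilience $1/51$, and polynomial size was known only for formulas and for NC. For a small resilience $\epsilon$ we can bring the size down to $O(sd^4)$, or keep it polynomial and bring the depth down to $(1+O(\sqrt\epsilon))\,d$.

The answer changes if the fault at a gate may depend on the path by which the gate is reached. We prove that polynomial-size circuits resilient to such faults compute only functions of depth $n^{o(1)}$. For monotone circuits this gives an unconditional $n^{\Omega(\log n/\log\log n)}$ lower bound.

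Our main construction carries Haeupler's interactive coding scheme over to circuits. The original gates are evaluated without any encoding, and errors are repaired by votes at meeting points on doubling scales.

## 1 Introduction

We study the cost of protecting a Boolean circuit against *short-circuit errors*, in which a gate outputs one of its inputs instead of their AND or OR. The adversary sees the circuit and its input. Its only constraint is a bound on the number of faulty gates along each path. We show that polynomial size always suffices against a constant fraction of such errors.

### 1.1 Prior Work

**From Unreliable Gates …** In von Neumann's model [vN56] gates fail at random, and a circuit is protected by replicating its wires and taking majorities. Worst-case failures need a restriction, since otherwise the adversary flips the output gate. Kleitman, Leighton and Ma [KLM97] introduced short-circuit errors. They showed that a circuit of size $s$ can be protected against $k$ such errors *in total* with $O(ks+k^{\log 3})$ gates.

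**… to Resilient Formulas.** Kalai, Lewko and Rao [KLR12] allowed a constant fraction of errors on *every path*. Using the correspondence between formulas and protocols [KW90], they reduced the problem to interactive coding [Sch92] and obtained resilient formulas of polynomial size. Braverman, Efremenko, Gelles and Yitayew [BEGY19] reached every fraction below $1/5$, which they showed to be the limit for formulas with subexponential blow-up.

**Resilient Circuits.** Efremenko, Haeupler, Kalai, Kamath, Kol, Resch and Saxena [EHK+22] asked whether a general circuit also has a resilient version of comparable size. They achieved size $s^{O(\log s)}$ with resilience $1/51$. Kalai and Saxena [KS25] achieved polynomial size, at polynomial depth, for circuits of polylogarithmic depth. The general case remained open. The obstacle is that undoing an error requires remembering earlier positions, and each remembered gate multiplies the size by $s$. A similar overhead appears in interactive coding with small memory [FHRW24].

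### 1.2 Our Results

**Resilient Circuits of Polynomial Size.** We answer the question positively. Every circuit of size $s$ and depth $d$ has an equivalent circuit of size $s\cdot d^{O(1)}$, depth $O(d)$ and resilience $1/40$ (Theorem 4.1). The transformation runs in polynomial time and preserves monotonicity.

**Small Overhead.** A second construction tolerates $k$ faults per path with size $O(sk^4)$ and depth $O(d+k)$ (Theorem 7.1). For circuits of polylogarithmic depth this gives constant resilience at size $s\cdot\mathrm{polylog}(s)$. With longer blocks it gives resilience $\epsilon$ at depth $(1+O(\sqrt\epsilon))d$, so the relative slowdown vanishes with the noise (Corollary 7.2).

**A Lower Bound for Path-Dependent Faults.** One can ask for the stronger guarantee that the formula obtained by unfolding the circuit is resilient. We show that a circuit of size $S$ with this property computes a function of depth $2^{O(\sqrt{\log S\log\log S})}$ (Theorem 3.1). The stronger guarantee is therefore impossible at polynomial size for monotone circuits. It is also impossible in general, unless all of P/poly has circuits of depth $n^{o(1)}$.

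**Meeting Points in a Circuit.** Our main construction takes its design from Haeupler's scheme [Hae14]. That scheme runs a protocol uncoded for $r$ steps between checks of constant cost. After a failed check it considers scales $1,2,4,\dots$. At each scale it finds two meeting points by rounding its position, an idea going back to [Sch92], and holds a vote whose length is proportional to the scale. We use these ingredients as follows.

**Template 1.1 (Making a Circuit Resilient).**

1. Cut the circuit into slabs of $r$ levels and make many unmodified copies of each slab.
2. Chain the copies of a slab with logically redundant wires, so that faults in successive copies lie on a common path.
3. Let each copy read its inputs from the matching copies below it. Check each input by two votes per scale, taken further along the chain. The largest scale at which the two votes agree overrides the value read.

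The new point is the second step. It lets us place the meeting points *beyond* a burst of errors rather than before it, so no earlier gate has to be remembered.

### 1.3 Organization

Section 2 defines the model and builds the gadgets. Section 3 proves the lower bound and is not needed afterwards. Section 4 gives the construction with resilience $1/40$. Section 5 explains what makes it wasteful, and Sections 6 and 7 present and analyze the construction with small overhead.

## 2 Definitions and Preliminaries

### 2.1 Circuits and Short-Circuit Errors

A *circuit* is a rooted directed acyclic graph. Its inner nodes are $\wedge$ and $\vee$ gates with two children, and its leaves are literals or constants. Paths run from gates to their children. The *size* is the number of gates, and the *depth* is the largest number of gates on a path. A circuit is *monotone* if no leaf is a negated variable. Logarithms are binary.

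A *fault pattern* declares some gates faulty and selects one child of each. A faulty gate outputs the value of its selected child. A circuit *tolerates $k$ faults* if its output is unchanged, on every input, by every pattern with at most $k$ faulty gates on each root-to-leaf path. As in [KS25], a circuit of depth $D$ has *resilience* $\epsilon$ if it tolerates $\lfloor\epsilon D\rfloor$ faults. This includes all patterns in which each path has at most an $\epsilon$ fraction of its own gates faulty.

Given a pattern, let $\Phi(v)$ be the largest number of faulty gates on a path starting at $v$. If some path from $u$ to $v$ contains $j$ faulty gates other than $v$, then
$$\Phi(u)\ge\Phi(v)+j. \tag{1}$$
Our constructions discard nodes that are unreachable from the root. In the analysis we keep these nodes and treat them as fault-free. The bound $\Phi\le k$ then holds at every node, because the first faulty gate on any path is reachable from the root.

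### 2.2 Slabs

Let $C$ be the given circuit, with size $s$, depth $d$ and root $g_0$. The *height* of a gate is the depth of the subcircuit rooted at it. For a parameter $r$, the *slab* $C_g$ consists of the gate $g$ and its descendant gates of height greater than $\mathrm{height}(g)-r$.

The slab has depth at most $r$, and $O(\min\{2^r,s\})$ gates and inputs. Each input is a leaf of $C$ or a gate $h$ of height at most $\mathrm{height}(g)-r$. We call such an $h$ an *input gate* of $C_g$. A sequence of gates, each an input gate of the slab of the previous one, has length at most $\lceil d/r\rceil$.

A slab is monotone in its inputs. Hence, if $g(x)=\beta$, a fault-free copy of $C_g$ outputs $\beta$ whenever it receives $\beta$ for every input gate $h$ with $h(x)=\beta$.

### 2.3 Backtracking Gadgets

A *gadget* is a circuit whose leaves are constants or inputs, where the inputs will be wired to other nodes. We need two gadgets. Both are versions of the backtracking walk with final confirmation steps [FRPU94, Hae14], and the first is a variant of the result of [KLR12].

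**Lemma 2.1.** *Let $B\ge1$.*

*(a) For every formula $F$ with $n$ leaves and depth $\Delta$ there is a gadget $R_B(F)$ of size $O(nB^3)$ and depth at most $3\Delta+11B+5$. It outputs the value of $F$ on its inputs whenever each of its paths has at most $B$ faults.*

*(b) There is a vote gadget $V_B$ with $2B+1$ inputs, size $O(B^4)$ and depth $O(B)$. It outputs $\beta$ whenever at most $w$ inputs differ from $\beta$ and each of its paths has at most $B-w$ faults.*

*In both gadgets every input is reachable from the output.*

*Proof.* Both gadgets are built from a set of states. A final state is labelled by an input. Every other state $\omega$ has a *retreat* state $\omega^-$ and a *step*. The step is either one successor state, or the $\wedge$ or $\vee$ of two successor states.

For counters $a,b\ge0$, let $N(\omega,a,b)$ be $0$ if $a>B$ and $1$ if $b>B$. Otherwise, it is the label of $\omega$ if $\omega$ is final, and in the remaining case
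$$N(\omega,a,b)=N(\omega^-,a+1,b)\ \vee\ \big(N(\omega^-,a,b+1)\wedge \mathrm{step}(\omega,a,b)\big). \tag{2}$$
Here $\mathrm{step}(\omega,a,b)$ is the step of $\omega$ with each successor $\omega'$ replaced by $N(\omega',a,b)$. The gadget consists of the nodes reachable from $N(\text{start},0,0)$, so $a$ and $b$ never both exceed $B$.

Fix $\beta$ and the input values. Suppose that an integer function $e\ge0$ on the states satisfies the following.

1. A final state whose input differs from $\beta$ has $e>B$.
2. A retreat does not increase $e$, and passing to a successor increases $e$ by at most one.
3. For each non-final $\omega$, either $e(\omega^-)<e(\omega)$, or giving the value $\beta$ to the successors with $e\le e(\omega)$ forces the step to be $\beta$.

Let the *debt* of $N(\omega,a,b)$ be $e(\omega)+a$ if $\beta=1$, and $e(\omega)+b$ if $\beta=0$. We claim that a node outputs $\beta$ if its debt, plus the largest number of faults on a gadget path from it, is at most $B$. For constants this follows from the definition, and for inputs from condition 1.

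For the induction step, view (2) as a formula with at most four arguments. Each argument has debt at most one larger than the node. Call an argument *cheap* if its debt is not larger. By induction, all cheap arguments equal $\beta$, and so do all arguments below a faulty gate of (2). The faults in (2) therefore have no effect.

It remains to evaluate (2) without faults. If $\beta=1$, then either the first argument is cheap, or the second is cheap and the step is $1$. If $\beta=0$, then the first argument is cheap, and either the second is cheap or the step is $0$. This proves the claim.

For (a), take the tree of $F$ and replace each leaf by a path of $B+1$ states, the last of which is final. The start state is the root. A retreat goes to the parent, and the root retreats to itself. Let $\beta$ be the value of $F$. Let $e(\omega)$ count the states on the path from the root to $\omega$, beginning with the first one whose value differs from $\beta$; if there is none, $e(\omega)=0$. Conditions 1–3 hold and $e(\text{start})=0$.

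A path without retreats has at most $3\Delta+2B$ gates. A retreat passes one gate if it increases $a$ and two if it increases $b$, and it undoes at most three gates of progress. The depth is thus at most $3\Delta+2B+4B+5(B+1)$.

For (b), the states are $(i,z)$ with $1\le i\le2B+1$ and $0\le z\le B+1$, and the start state is $(1,0)$. The state $(i,B+1)$ is final and labelled by input $i$. The successor of $(i,z)$ is $(i,z+1)$. Its retreat is $(i,z-1)$ if $z>0$, and $(i+1,0)$ otherwise. The extra state $(2B+2,0)$ is reached only after $2B+1$ retreats, so it occurs only in constants.

Let $e(i,z)$ be the number of inputs $j\ge i$ that differ from $\beta$, plus $z$ if input $i$ is one of them. Conditions 1–3 hold and $e(1,0)\le w$. A path has at most $2B+1$ retreats and hence at most $3B+2$ steps.

In both cases the size is $O(B^2)$ times the number of states. Each input is reached by steps alone in (a), and by $i-1\le 2B$ evenly split retreats followed by steps in (b). ∎

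### 2.4 Anchoring

Let $G$ be a gadget and $v$ a node. To *anchor $G$ at $v$ with strength $j$*, replace every leaf $w$ of $G$, including the constants, by the *tether* $T_{j+1}$, where
$$T_0=v,\qquad T_{i+1}=w\vee(w\wedge T_i).$$
This adds $2(j+1)$ to the depth, and $2(j+1)$ gates per distinct leaf. The anchor $v$ and the original leaves are all reachable from the output.

**Lemma 2.2.** *Let $u$ be the output of the anchored gadget. If $\Phi(u)-\Phi(v)\le j$, then every path within $G$ has at most $j$ faults, and every tether outputs the value of the leaf it replaces.*

*Proof.* By (1), every path from $u$ to $v$ has at most $j$ faulty gates other than $v$. A path within $G$ extends to such a path, which gives the first claim.

Each tether also lies entirely on such a path, so one of its $j+1$ stages has no fault. That stage outputs $w$ whatever the value of $T_i$. All later gates of the tether receive $w$ on both inputs and therefore output $w$, whether faulty or not. ∎

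### 2.5 Remarks on the Fault Model

**Redundant Wires.** Tethers do not change the computed function, but they create paths, and every path constrains the adversary. We use this feature of the definition deliberately. It has no analogue in formulas, and Section 3 shows that some such difference has to be exploited.

**Constants.** Constant leaves can be avoided if negated variables are allowed. For $0\le i,j\le k$ let $U(i,j)=U(i+1,j)\wedge U(i,j+1)$, with $U(k+1,j)=x_1$ and $U(i,k+1)=\neg x_1$. If $x_1=0$, induction shows that $U(i,j)=0$ whenever $j+\Phi(U(i,j))\le k$. The case $x_1=1$ is symmetric. Thus $U(0,0)$ computes $0$ under $k$ faults per path, and its dual computes $1$. Substituting them costs $O(k^2)$ gates and depth $2k+1$. Our upper bounds leave room for this.

## 3 Resilience of Circuits vs. Formulas

### 3.1 The Difficulty of Backtracking in a Circuit

A circuit can be viewed as a protocol that walks from the root to a leaf, with each fault forcing one move. In a formula, a gate determines the whole walk leading to it. The parties can therefore backtrack for free, and the adversary can react to the full history.

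In a circuit the parties lose the first ability and the adversary loses the second. A withdrawn manuscript of Haeupler and Resch [HR18] already observed that resilient circuits, unlike resilient formulas, need not yield resilient protocols.

To give the adversary its power back, consider the *unfolding* of a circuit. This is the formula with one copy of each node for every path that leads to it from the root. If the unfolding tolerates $k$ faults, then so does the circuit. We show that this stronger property is expensive.

### 3.2 The $n^{\Omega(\log n/\log\log n)}$ Limit for Path-Dependent Faults

**Theorem 3.1.** *Fix $0<\epsilon<1$. If $f$ has a circuit of size $S\ge4$ whose unfolding has resilience $\epsilon$, then $f$ has a formula of depth $2^{O(\sqrt{\log S\log\log S})}$. The formula is monotone if the circuit is.*

We use the theorem of Karchmer and Wigderson [KW90]. Suppose Alice holds $x\in f^{-1}(1)$ and Bob holds $y\in f^{-1}(0)$, and a deterministic $c$-bit protocol always finds a literal that is true on $x$ and false on $y$. Then $f$ has a formula of depth $c$ over the literals that the protocol outputs.

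Our protocol skips most of the circuit by jumping between meeting points. They are chosen like the sampled hierarchy of Thorup and Zwick [TZ06].

*Proof.* Assume that $f$ is not constant. Let $D\le S$ be the depth and $k=\lfloor\epsilon D\rfloor$.

**Margins.** For $z\in\{x,y\}$, let $\mu_z(v)$ be the least number of faults per path that can make the unfolding of $v$ output $1-f(z)$ on $z$, or $\infty$ if this is impossible. Put $\mu=\min\{\mu_x,\mu_y,k+1\}$. The root has $\mu=k+1$, and any leaf with $\mu>0$ is a valid answer. The parties can *query* $\mu(v)$ by exchanging $O(\log S)$ bits. Every gate $v$ satisfies two properties.

- **(M1)** Each child has margin at least $\mu(v)-1$. Indeed, one more fault short-circuits $v$ to that child.
- **(M2)** Some child has margin at least $\mu(v)$.

To see (M2), let $v$ be an $\vee$ gate; the other case is dual. Both children have $\mu_y\ge\mu_y(v)$, since making either one $1$ makes $v$ equal to $1$. Some child has $\mu_x\ge\mu_x(v)$, since fault patterns in the two disjoint subformulas can be combined.

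Now layer the circuit. Take vertices $(v,t)$ for *times* $0\le t\le D$. Join $(v,t)$ to $(v',t+1)$ for each child $v'$ of $v$, or to $(v,t+1)$ if $v$ is a leaf. Keep the $N=O(S^2)$ vertices reachable from $(\text{root},0)$. Properties (M1) and (M2) persist, and every vertex at time $D$ is a leaf. Write $t(u)$ for the time of $u$.

**Meeting points.** Fix an integer $L\ge 1$, and put $Q=\lceil N^{1/L}(1+\ln N)\rceil$ and $K=\lceil L/\epsilon\rceil$. Let $P_0$ be the set of all vertices. For each vertex with more than $Q$ proper descendants in $P_i$, list the $Q$ earliest of them, breaking ties arbitrarily. Let $P_{i+1}$ be a smallest set that meets all these lists.

The greedy algorithm gives $|P_{i+1}|\le|P_i|(1+\ln N)/Q\le|P_i|N^{-1/L}$. Hence $|P_{L-1}|\le Q$ and $P_L=\emptyset$.

Call $(u,T)$ *$i$-clear* if $u$ has no proper descendant in $P_{i+1}$ at a time at most $T$. In that case $u$ has at most $Q$ proper descendants in $P_i$ at such times.

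**Claim.** *If $(u,T)$ is $i$-clear and $t(u)\le T\le D$, then $n_i=Q\,(K(\log D+5))^i$ queries suffice to find a descendant $w$ of $u$ at time $T$ with $\mu(w)\ge\mu(u)-\frac iK(T-t(u))$.*

For $i=0$, query all descendants at time $T$ and use (M2).

For $i\ge1$, query $u$ and its proper descendants in $P_i$ up to time $T$. Among these vertices let $v$ be a latest one with
$$\mu(v)\ge\mu(u)-\tfrac iK\,(t(v)-t(u)). \tag{3}$$
Starting from $w=v$, we advance a descendant $w$ until it reaches time $T$. With $\tau=t(w)-t(v)$, we maintain
$$\mu(w)\ge\mu(v)-\tfrac{i-1}K\,\tau .$$
While $\tau<K$, move to a child given by (M2). Afterwards let $T'=\min\{T,\ t(w)+\lfloor\tau/K\rfloor\}$.

The pair $(w,T')$ is $(i-1)$-clear. Otherwise $w$ has a proper descendant in $P_i$ at a time at most $T'$. By (M1) its margin is at least $\mu(v)-\frac iK\tau$, so it satisfies (3) and is later than $v$, a contradiction. We can thus advance to time $T'$ by induction, which preserves the invariant. At time $T$, the invariant and (3) give the required margin.

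At most $K$ recursive calls start with $\tau\in[2^jK,2^{j+1}K)$, because each advances by at least $2^j$ or reaches $T$. The number of queries is therefore at most $Q+1+2K+K(\log D+1)\,n_{i-1}\le n_i$. This proves the claim.

Apply the claim to the root with $T=D$ and $i=L-1$. It finds a leaf with $\mu\ge k+1-\epsilon D>0$. For $L=\lceil\sqrt{\log S/\log\log S}\,\rceil$, the communication is $O(n_{L-1}\log S)=2^{O(\sqrt{\log S\log\log S})}$. ∎

**Corollary 3.2.** *Fix $0<\epsilon<1$.*

*(a) There is a function of $n$ variables with polynomial-size monotone circuits for which every monotone circuit whose unfolding has resilience $\epsilon$ has size $n^{\Omega(\log n/\log\log n)}$.*

*(b) If every function in P/poly has polynomial-size circuits whose unfoldings have resilience $\epsilon$, then every function in P/poly has circuits of depth $n^{o(1)}$.*

*Proof.* Göös and Pitassi [GP14] give a function with polynomial-size monotone circuits and monotone depth $\Omega(\sqrt n)$. For this function Theorem 3.1 yields $\log S\log\log S=\Omega(\log^2n)$, which is (a). Part (b) is the theorem with $S=n^{O(1)}$. ∎

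## 4 A Simple Construction with Logarithmic Blocks

### 4.1 Overview

We make copies $Z_g(t,a)$ of each gate $g$ and call $t$ the *time*. The copies at time $t$ are anchored at the copies at time $t+1$. Spoiling a time therefore uses up faults on a common path, and few times can be spoiled.

A copy must read its inputs from unspoiled times. Think of two players, one who wants the output $1$ and one who wants $0$. Either may pay to skip ahead in time. The coordinate $a$ is the time charged to the first player, and $t-a$ is charged to the second. If time runs out, whoever paid more loses. The player who is right pays essentially only for spoiled times, and so can afford to skip all of them.

### 4.2 Construction

We may assume $d\ge40$, since otherwise $C$ already has resilience $1/40$. Let $q=1000$, let $\lambda$ be a large integer constant, and set
$$r=\lceil\log d\rceil,\qquad B=\lambda r,\qquad \kappa=\lambda\lceil d/r\rceil,\qquad k=\kappa B,\qquad m=\lceil2.01\,\kappa\rceil .$$
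A *position* is a pair of integers $(t,a)$ with $0\le a\le t$.

Time is skipped in windows. Their offsets and widths are given by $o_0=0$, $w_j=\lfloor o_j/q\rfloor+1$ and $o_{j+1}=o_j+w_j$. The allowed payments for window $j$ form the set $I_j=\{\lfloor iw_j/q\rfloor:0\le i\le q\}$. For each integer $0\le y\le w_j$, some $\alpha\in I_j$ satisfies $y\le\alpha\le y+w_j/q$.

Let $\mathrm{Th}_\theta$ be the function that is $1$ when at least $\theta$ of its arguments are $1$. On $w$ arguments it has a monotone formula of depth $O(\log w)$ that can be constructed in polynomial time [AKS83].

For a gate $h$ and a time $t$, define formulas $S_j$ as follows. If $t+o_j\ge m$, then $S_j(a)=Z_h(t+o_j,a)$. Otherwise
$$S_j(a)=\bigvee_{\alpha\in I_j}\Big(S_{j+1}(a+\alpha)\ \wedge\ \mathrm{Th}_{w_j-\alpha}\big(Z_h(t+o_j+i,a):0\le i<w_j\big)\Big).$$
The *selector* $\mathrm{Sel}_h(t,a)$ is $S_0(a)$. The offsets grow geometrically, so this formula has depth $O(\log m)$.

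> **Construction 1.**
>
> 1. For $t\ge m$, let $Z_g(t,a)$ be the constant $1$ if $a<t/2$, and $0$ otherwise.
> 2. For $1\le t\le m$, let $H_g(t)$ be a balanced $\vee$-tree over $Z_g(t,0),\dots,Z_g(t,t)$.
> 3. For $t<m$, unfold $C_g$ and replace each input gate $h$ by $\mathrm{Sel}_h(t,a)$. Call the resulting formula $F$. Let $Z_g(t,a)$ be $R_B(F)$, anchored at $H_g(t+1)$ with strength $B$.
> 4. The root is $R_k(\mathrm{Sel}_{g_0}(0,0))$.

The graph is acyclic, since passing from one copy to the next either lowers the height of $g$, or keeps $g$ and increases $t$.

### 4.3 Proof of Correctness

**Theorem 4.1.** *Every circuit of size $s$ and depth $d$ can be converted in polynomial time into an equivalent circuit of size $s\cdot d^{O(1)}$, depth $O(d)$ and resilience $1/40$. The conversion preserves monotonicity.*

**Proof Outline.** We show that a copy is correct if its time is unspoiled and the player who is right can still pay for all remaining faults. A selector needs only the second condition, and this condition holds at the root.

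**Potential.** Fix an input $x$ and a pattern with at most $k$ faults per path. Let $\phi_g(t)=\max_a\Phi(Z_g(t,a))$. Because of the anchors, $\phi_g$ is non-increasing, and it vanishes for $t\ge m$. For an input gate $h$ of $C_g$ we have $\phi_h(t)\le\phi_g(t)$, since $Z_h(t,a)$ occurs in $\mathrm{Sel}_h(t,a)$.

Time $t$ is *spoiled* for $g$ if $\phi_g(t)-\phi_g(t+1)>B$. Let $\mathrm{paid}_1(t,a)=a$ and $\mathrm{paid}_0(t,a)=t-a$. A position is *solvent* for $g$ if
$$\mathrm{paid}_{g(x)}(t,a)+\phi_g(t)/B\ \le\ \kappa+t/q .$$
Call $g$ *sound* if $Z_g(t,a)$ outputs $g(x)$ at every solvent position with an unspoiled time.

**Proofs.**

**Lemma 4.2.** *If $h$ is sound and $(t,a)$ is solvent for $h$, then the formula $\mathrm{Sel}_h(t,a)$ has value $h(x)$ on the values that its inputs carry.*

*Proof.* Let $\beta=h(x)$. Call $(j,a')$ *admissible* if
$$\mathrm{paid}_\beta(t+o_j,a')+\phi_h(t+o_j)/B\ \le\ \kappa+(t+\beta o_j)/q .$$
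The pair $(0,a)$ is admissible. If $(j,a')$ is admissible, then $(t+o_j+i,a')$ is solvent for all $0\le i<w_j$. Indeed, the amount paid is unchanged if $\beta=1$, and it grows by $i\le o_j/q$ if $\beta=0$.

We show by downward induction on $j$ that $S_j(a')=\beta$ for admissible pairs. If $t+o_j\ge m$, this time is unspoiled and soundness applies.

Otherwise let $y$ be the number of spoiled times in window $j$. At most $y$ arguments of the threshold differ from $\beta$. Moreover, $\phi_h/B$ drops by at least $y$ from time $t+o_j$ to time $t+o_{j+1}$.

If $\beta=1$, choose $\alpha\in I_j$ with $y\le\alpha\le y+w_j/q$. The threshold is then $1$ and $(j+1,a'+\alpha)$ is admissible, so this term is $1$.

If $\beta=0$, consider any $\alpha$. If $w_j-\alpha>y$, the threshold is $0$. Otherwise the amount paid grows by $w_j-\alpha\le y$, so $(j+1,a'+\alpha)$ is admissible. Every term is thus $0$. ∎

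**Lemma 4.3.** *Every gate is sound.*

*Proof.* We use induction on the height of $g$. Let $(t,a)$ be solvent with $t$ unspoiled, and let $\beta=g(x)$.

If $t\ge m$, then $\mathrm{paid}_\beta(t,a)\le\kappa+t/q<t/2$, since $0.499\cdot2.01>1$. The constant $Z_g(t,a)$ is therefore $\beta$.

If $t<m$, then $\Phi(Z_g(t,a))-\Phi(H_g(t+1))\le\phi_g(t)-\phi_g(t+1)\le B$. By Lemmas 2.2 and 2.1(a), the copy outputs the value of its formula $F$. The position is solvent for every input gate $h$ with $h(x)=\beta$, because $\phi_h\le\phi_g$. By Lemma 4.2 the selectors of these gates have value $\beta$, and hence so does $F$. ∎

*Proof of Theorem 4.1.* The position $(0,0)$ is solvent for $g_0$, since $\phi_{g_0}(0)\le k=\kappa B$. By Lemmas 4.3, 4.2 and 2.1(a), the root outputs $g_0(x)$. The circuit is thus equivalent to $C$ and tolerates $k$ faults.

A copy, together with its tethers and the following tree $H_g$, has depth $13B+O(r+\log m)$. This is $(13+o(1))B$, where $o(1)$ refers to $\lambda\to\infty$ and is uniform in $d$. A path meets at most $m+\lceil d/r\rceil=(2.01+o(1))\kappa$ non-constant copies. The root gadget has depth $(11+o(1))k$.

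The total depth is therefore at most $(37.13+o(1))k$. For a large constant $\lambda$ it stays below $40k$ even after the constants are removed. Finally, $k=O(d)$, and each of the $O(sm^2)$ gadgets has size $d^{O(1)}$. ∎

## 5 Problems and Solutions for Constant-Size Blocks

### 5.1 Problems with Constant-Size Blocks

Construction 1 encodes every slab, which costs a constant factor in depth even when faults are rare. Its selectors are also large formulas. We would rather leave the slabs uncoded and spend only $O(1)$ extra depth on each. Three things stand in the way.

- The trees $H_g$ have logarithmic depth.
- A single fault in an unprotected selector can trigger a long skip.
- Each of the $\Theta(m^2)$ positions has its own selector.

### 5.2 Our Solutions

**Local Anchors.** We replace the payment $a$ by a signed score $c$, and anchor each copy at only three copies of the next time. The score will change more slowly than time passes. These local wires then connect all the copies that the analysis needs to compare.

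**Votes Proportional to the Scale.** As in [Hae14], a move over a distance $\ell$ is decided by a vote of length $\Theta(\ell)$. We anchor this vote $\Theta(\ell)$ time steps ahead. It can fail only if $\Omega(\ell)$ faults are used up within that interval. A path that traverses the vote also advances the time by $\Omega(\ell)$, which pays for the vote's depth.

**Meeting Points.** At scale $\ell$ we round both coordinates to multiples of $\ell$. All positions with the same rounding share their votes, so only a few large votes are built.

## 6 Our Construction

### 6.1 Positions, Meeting Points and Windows

Let $k,r\ge1$ be integers, and let $m$ be the least power of two with $m\ge1100k$. A *position* is now a pair of integers $p=(t,c)$ with $|c|\le t$. We use the partial order
$$(t,c)\preceq(t',c')\iff|c'-c|\le t'-t .$$
For a *scale* $\ell\in\{2,4,\dots,m\}$, the *meeting point* of $p$ is
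$$p_\ell=(t_\ell,c_\ell)=\big(\ell\lfloor t/\ell\rfloor,\ \ell\lfloor c/\ell\rfloor\big).$$
It determines $p_{2\ell}$. It also determines an *anchor position* $(t_\ell+2\ell,c_\ell)$ and two *windows* of $8\ell+1$ positions each:
$$W^+_\ell=\{(t_\ell+\tau,\ c_\ell+2\ell):4\ell\le\tau\le12\ell\},\qquad W^-_\ell=\{(t_\ell+\tau,\ c_\ell-\ell):4\ell\le\tau\le12\ell\}.$$

We identify the signs $\pm$ with $\pm1$. Since $0\le t-t_\ell<\ell$ and $0\le c-c_\ell<\ell$, the anchor position has time greater than $t+\ell$ and satisfies
$$p\preceq(t_\ell+2\ell,c_\ell)\preceq(t+3\ell,c). \tag{4}$$
For the same reason, every $(t',c')\in W^\sigma_\ell$ satisfies
$$3\ell<t'-t\le12\ell,\qquad \ell\le\sigma(c'-c)\le2\ell,\qquad (t+\ell,c)\preceq(t',c'). \tag{5}$$
In particular, all these pairs are positions.

### 6.2 The Circuit

> **Construction 2.**
>
> 1. **Time-out.** For $t\ge m$, let $Z_g(t,c)$ be the constant $1$ if $c>0$, and $0$ otherwise.
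> 2. **Verification.** Let $g$ be a gate, $h$ an input gate of $C_g$, and $p=(t,c)$ a position with $t<m$. Set $A^+_{2m}=1$ and $A^-_{2m}=0$. For each scale $\ell$ and sign $\sigma$, define two *votes*:
>    - $M^\sigma_\ell$ is $V_{4\ell}$ on the inputs $Z_h(p')$ with $p'\in W^\sigma_\ell$.
>    - $A^\sigma_\ell$ is $V_{9\ell+1}$ on the inputs $A^+_{2\ell}$, $A^-_{2\ell}$ and $M^\sigma_\ell$, each repeated $6\ell+1$ times.
>
>    Both are anchored at $Z_g(t_\ell+2\ell,c_\ell)$ with strength $3\ell$. They depend only on $(g,h,\ell,\sigma,p_\ell)$ and are built once for each such tuple.
> 3. **Computation.** For $t<m$, take a plain copy of $C_g$. In place of each input gate $h$ put a depth-three formula for
> $$Y_h=\mathrm{Maj}\big(A^+_2,\ A^-_2,\ Z_h(p)\big).$$
>    Anchor this gadget with strength $0$ at $Z_g(t+1,c-1)\vee Z_g(t+1,c)\vee Z_g(t+1,c+1)$. Its output is $Z_g(p)$.
> 4. **Output.** The root is $V_{2k}$ on the inputs $Z_{g_0}(t,0)$ with $0\le t\le4k$.

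Wires between the votes $A^\pm_\ell$ go to larger scales. Passing from one copy to the next either lowers the height of $g$, or keeps $g$ and increases the time. The graph is therefore acyclic.

## 7 Analysis and Proof of Correctness

**Theorem 7.1.** *Let $C$ have size $s$ and depth $d$, and let $k,r\ge1$. Construction 2 is equivalent to $C$ and tolerates $k$ faults. It has size $O(s\cdot\min\{2^r,s\}\cdot k^4)$ and depth at most $d+O(d/r+rk)$. It is monotone if $C$ is, and it can be built in time polynomial in $s$ and $k$.*

**Corollary 7.2.** *There is a constant $\epsilon_0>0$ such that, for every $0<\epsilon\le\epsilon_0$, every circuit of size $s$ and depth $d$ has equivalent circuits of resilience $\epsilon$ with*

*(a) size $O(sd^4)$ and depth $O(d)$;*

*(b) size $O(s^2d^4)$ and depth at most $(1+O(\sqrt\epsilon))\,d$.*

**Proof Outline.** We call a position safe if, starting from it, faults are used up slowly at every scale. At a safe position the slab and all votes work, and few positions are unsafe. For each input gate we find a scale beyond which its own faults are sparse, and we show that both votes at this scale are correct. The faults skipped on the way pay for the move.

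**Potential.** Fix an input $x$ and a pattern with at most $k$ faults per path. Let $\phi_g(p)=\Phi(Z_g(p))$. It lies in $[0,k]$ and vanishes for $t\ge m$. The wires of step 3 give
$$\phi_g(p)\ge\phi_g(p')\ \text{ if } p\preceq p',\qquad \phi_g(p)\ge\phi_h(p)\ \text{ if $h$ is an input gate of } C_g. \tag{6}$$

The position $p=(t,c)$ is *safe* for $g$ if
$$\phi_g(t,c)-\phi_g(t+\tau,c)<\tau\qquad\text{for all integers }\tau\ge1 .$$
Let $\sigma=+1$ if $g(x)=1$, and $\sigma=-1$ otherwise. The position is *solvent* for $g$ if
$$12\,\sigma c+m-t\ >\ 1080\,\phi_g(p). \tag{7}$$

**Proofs.** The first lemma is a discrete form of Riesz's rising sun lemma.

**Lemma 7.3.** *Let $|c|\le t_1<t_2$, and suppose that $n$ of the positions $(t,c)$ with $t_1\le t<t_2$ are unsafe for $g$. Then $\phi_g(t_1,c)-\phi_g(t_2+y,c)\ge n+y$ for some integer $y\ge0$.*

*Proof.* Repeatedly take the first unsafe time $t\in[t_1,t_2)$ that is not yet covered, and cover an interval $[t,t+\tau)$ across which $\phi_g(\cdot,c)$ drops by at least $\tau$. These intervals are disjoint. Let $y$ be the amount by which the last one extends beyond $t_2$, or $0$ if none does. Their total length is at least $n+y$, and they lie in $[t_1,t_2+y)$. Summing the drops proves the lemma. ∎

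**Lemma 7.4.** *Let $p=(t,c)$ be safe for $g$, with $t<m$. Then $Z_g(p)$ outputs the fault-free value of the gadget in step 3 on the values that its inputs carry. Moreover, for every input gate $h$, scale $\ell$ and sign $\sigma$, the votes used at $p$ behave as follows.*

- *$M^\sigma_\ell$ outputs $\beta$ if at most $\ell$ of its inputs differ from $\beta$.*
- *$A^\sigma_\ell$ outputs the majority of $A^+_{2\ell}$, $A^-_{2\ell}$ and $M^\sigma_\ell$.*

*Proof.* Safety with $\tau=1$ gives $\phi_g(p)=\phi_g(t+1,c)$. Lemma 2.2 therefore applies with $j=0$ to the gadget in step 3.

Every vote $u$ of scale $\ell$ used at $p$ is a descendant of $Z_g(p)$, so $\Phi(u)\le\phi_g(p)$. By (4), (6) and safety, its anchor $v$ has $\Phi(v)\ge\phi_g(t+3\ell,c)>\phi_g(p)-3\ell$. Lemma 2.2 thus applies with $j=3\ell$. Both claims now follow from Lemma 2.1(b), since $\ell+3\ell=4\ell$ and $(6\ell+1)+3\ell=9\ell+1$. ∎

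**Lemma 7.5.** *If $p$ is safe and solvent for $g$, then $Z_g(p)$ outputs $g(x)$.*

*Proof.* We use induction on the height of $g$. Let $p=(t,c)$ and $\beta=g(x)$, and let $\sigma$ be the sign in (7). If $t\ge m$, then (7) gives $\sigma c>0$, so the constant $Z_g(p)$ is $\beta$.

Let $t<m$. By Lemma 7.4 and the monotonicity of the slab, it suffices to show that $Y_h=\beta$ for every input gate $h$ with $h(x)=\beta$. By (6), $p$ is solvent for such an $h$. Put
$$\psi(\tau)=\phi_h(t,c)-\phi_h(t+\tau,c).$$
This function is non-decreasing and at most $k$. Let $\ell^*\in\{1,2,4,\dots\}$ be minimal such that $\psi(\tau)\le\tau/15$ for all $\tau\ge\ell^*$. Then $\ell^*\le m$, since $m\ge15k$. If $\ell^*>1$, some $\tau\in[\ell^*/2,\ell^*)$ has $\psi(\tau)>\tau/15$, and therefore
$$\psi(\ell^*)>\ell^*/30 . \tag{8}$$
Call a scale $\ell\in\{2,4,\dots,m\}$ *large* if $\ell\ge\ell^*$.

*A window at a large scale $\ell$ has at most $\ell$ positions that are unsafe for $h$.* Let the window consist of the positions $(t',c')$ with $t_1\le t'<t_2$, and suppose that $n$ of them are unsafe. Take $y$ from Lemma 7.3. By (5) we have $t_2\le t+13\ell$ and $|c'-c|\le2\ell$. Hence $(t_2+y,c')\preceq(t+15\ell+y,c)$, and also $p\preceq(t_1,c')$. It follows from (6) that
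$$n+y\ \le\ \psi(15\ell+y)\ \le\ \ell+y/15,$$
so $n\le\ell$.

*At every large scale, $A^\sigma_\ell=\beta$.* By (5), moving from $p$ into $W^\sigma_\ell$ raises $12\sigma c$ by at least $12\ell$ and raises $t$ by at most $12\ell$. It does not raise $\phi_h$. All positions of this window are therefore solvent for $h$.

By induction, at most $\ell$ inputs of $M^\sigma_\ell$ differ from $\beta$, so $M^\sigma_\ell=\beta$ by Lemma 7.4. We have $A^\sigma_{2m}=\beta$ by definition. Going down through the large scales, each $A^\sigma_\ell$ is a majority with the two arguments $A^\sigma_{2\ell}$ and $M^\sigma_\ell$ equal to $\beta$.

*The case $\ell^*=1$.* Here $p$ is safe for $h$, so $Z_h(p)=\beta$ by induction. Since also $A^\sigma_2=\beta$, we get $Y_h=\beta$.

*The case $\ell^*>1$.* By (5), moving from $p$ into the opposite window $W^{-\sigma}_{\ell^*}$ lowers the left side of (7) by at most $24\ell^*+12\ell^*=36\ell^*$. By (5), (6) and (8), it lowers $1080\,\phi_h$ by at least $1080\,\psi(\ell^*)>36\ell^*$. This window is thus solvent for $h$ as well, and $M^{-\sigma}_{\ell^*}=\beta$.

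Together with $A^\sigma_{2\ell^*}=\beta$, this gives $A^{-\sigma}_{\ell^*}=\beta$. Now $A^+_{\ell^*}=A^-_{\ell^*}=\beta$. The same then holds at every smaller scale, and so $Y_h=\beta$. ∎

*Proof of Theorem 7.1.* Consider the positions $(t,0)$ with $0\le t\le4k$. All of them are solvent for $g_0$, since $m-4k>1080k$. By Lemma 7.3 at most $k$ of them are unsafe, so by Lemma 7.5 at most $k$ inputs of the root gadget $V_{2k}$ are wrong. Each path in that gadget has at most $k$ faults. By Lemma 2.1(b) it outputs $g_0(x)$.

For the size, fix $g$. There are $m^2$ positions with $t<m$, and each has a copy of size $O(\min\{2^r,s\})$. For each of the $O(\min\{2^r,s\})$ input gates and each scale $\ell$, there are at most $2(m/\ell)^2$ meeting points. Each carries four votes of size $O(\ell^4)$, including their tethers. The sum over all scales is $O(m^4)=O(k^4)$, which gives the stated size.

For the depth, the root gadget contributes $O(k)$. Cut the rest of a path at the non-constant nodes $Z_g(p)$. Time never decreases along the path, and each piece except the last moves to an input gate or increases the time. There are thus at most $\lceil d/r\rceil+m$ pieces.

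Each piece has at most $r+7$ gates from step 3. If it enters votes, and $\ell$ is the largest scale it reaches, then it has $O(2+4+\dots+\ell)=O(\ell)$ further gates. Unless it is the last piece, it ends at an anchor or window position of scale $\ell$, and so it increases the time by more than $\ell$. These scales therefore sum to at most $2m$ along the path. The depth is at most
$$(r+7)\big(\lceil d/r\rceil+m\big)+O(m)=d+O(d/r+rk).$$
The construction introduces no negations and is explicit. ∎

*Proof of Corollary 7.2.* For (a), take $r=1$ and $k=d$. For (b), note that $C$ itself has resilience $\epsilon$ if $\epsilon d<1$. Otherwise take $k=\lceil2\epsilon d\rceil$ and $r=\lceil1/\sqrt\epsilon\,\rceil$. The depth is then at most $(1+O(\sqrt\epsilon))d$. For small $\epsilon_0$ this is at most $2d$, so tolerating $k$ faults gives resilience $\epsilon$. ∎

We close with three remarks on what is left open.

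- The two terms $d/r$ and $rk$ are the cost of checking and the cost of lost blocks, and we balance them as in [Hae14]. We do not know whether the resulting $\sqrt\epsilon$ is optimal for circuits.
- We have not optimized the constant $1/40$ or the factor $k^4$. The best resilience attainable at polynomial size is open. So is whether size $O(sk)+\mathrm{poly}(k)$, which [KLM97] achieve for $k$ faults in total, is attainable for $k$ faults per path at depth $O(d+k)$.
- For non-monotone circuits, the lower bound of Section 3 is conditional. An unconditional superpolynomial bound would separate P/poly from non-uniform NC$^1$, because a formula is its own unfolding and can be made resilient at polynomial cost [KLR12].
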